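# Cells of simplices and one-dependent colourings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every graph of degree at most $D$ carries a one-dependent random proper colouring with $17D$ colours, whose law is invariant under all automorphisms. This is optimal up to the constant. In particular the least number of colours of a stationary one-dependent colouring of $\mathbf Z^d$, which Holroyd and Liggett asked for and bounded by $4^d$, grows linearly with $d$. The construction resolves each conflict by the alternating sum of the cells of a simplex. This gives a signed measure with the right marginals, and our main result is that it is positive. The method applies to any sufficiently sparse system of local constraints. It also gives colourings with $D+1$ colours and range of dependence $O(\log D\,\log^*D)$.

**Introduction.** A random colouring of a graph is *$k$-dependent* if its restrictions to any two sets at distance greater than $k$ are independent. A proper colouring of $\mathbf Z$ cannot be produced from independent random variables by a translation-invariant rule of finite range [H-S-W]. Nevertheless Holroyd and Liggett [H-L1] found a stationary one-dependent proper colouring of $\mathbf Z$ with four colours. They asked for the least number $q(d)$ of colours of such a colouring of $\mathbf Z^d$, and proved
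$$\frac{(d+1)^{d+1}}{d^d}\le q(d)\le 4^d .$$
The lower bound is linear in $d$. The upper bound comes from superposing colourings of lines.

Later work obtained more symmetry at the price of a longer range. Holroyd [H] constructed isometry-invariant finitely dependent colourings of $\mathbf Z^d$. Timár [T] treated graphs of degree at most $D$, with range 2 or 4 and a number of colours exponential in $D^2$. Akbari et al. [Ak] reached $D+1$ colours, with a range inherited from distributed colour reduction. We know of no improvement on the exponential bound for $q(d)$.

Our main result implies
$$e\,d<q(d)\le 34\,d .$$
More generally $17D$ colours suffice on every graph of degree at most $D$, and the law on a set of vertices depends only on the subgraph that it induces. So the order of growth of $q(d)$ is settled. Its exact value is not, and for $d=2,3$ the bound $4^d$ remains better.

Our construction resembles that of trialgebras by Loday and Ronco [L-R]. They attach three operations $\dashv,\vdash,\perp$ to the two ends and the interior of an interval. On marked words these keep the marks of the left factor, of the right factor, or of both, and iterating them produces the cells of all the standard simplices.

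We read a mark as the instruction to erase a colour. When two neighbours have the same colour, we apply
$$(\text{erase the left one})+(\text{erase the right one})-(\text{erase both}).$$
Each term removes the conflict. But if either vertex is forgotten, two terms cancel and nothing happens to the other vertex. For a constraint on more vertices the cells of a simplex do the same job. This cancellation yields one-dependence. We use the cells, the notation and the Poincaré polynomials of [L-R], but not their Koszulness theorem.

Several other ideas are borrowed. Redrawing the variables of a violated constraint, and counting runs by decoding them backwards, come from Moser and Tardos [M-T]. Proving positivity by induction on ratios is the method of Shearer [Sh] and of Scott and Sokal [S-S]. The use of signed local models for families of consistent marginals appears in [A-B].

There are five sections.

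1. Constraints and cells of simplices
2. The signed insertion process
3. Marginals and independence of the order
4. Positivity
5. Colourings with $D+1$ colours

Section 1 defines the erasing operator and Section 2 iterates it. Section 3 characterizes the resulting signed measure, which shows that the vertices may be inserted in any order. Section 4 uses this freedom to prove positivity, by inserting a prescribed vertex last. Section 5 reduces the number of colours.

**Convention.** Graphs are simple and countable, and colourings are proper. The Poincaré polynomial of the standard simplex is
$$p(\Delta^k,t)=\sum_{\text{cells }C}t^{\dim C}=\frac{(1+t)^{k+1}-1}{t}.$$
Throughout, $q\ge2$ and $\alpha=1/17$.

## 1. Constraints and cells of simplices

**1.1 Definitions.** A *system of constraints* on a countable set $V$ consists of:

- a set $L_v$ of $q$ letters for each $v\in V$;
- a family of finite subsets $c\subset V$ with $|c|\ge2$, called *constraints*, each vertex lying in finitely many of them;
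- a set $F_c\subset\prod_{v\in c}L_v$ of forbidden patterns for each constraint.

Let $m_c$ be the largest number of forbidden patterns on $c$ that agree outside one vertex of $c$. The system is *sparse* if
$$\sum_{c\ni v}m_c\;p(\Delta^{|c|-2},13)\le \alpha q\qquad\text{for every }v\in V .$$

An *assignment* $y$ gives a letter of $L_v$ to each $v$ in some subset of $V$, its domain. It *violates* $c$ if its domain contains $c$ and $y|_c\in F_c$. It is *admissible* if it violates no constraint. We denote by $\Omega_S$ the set of admissible assignments with domain $S$.

We write $y\setminus C$ for the result of erasing the letters on $C$, and extend this operation linearly to formal combinations of assignments.

**1.2 Examples.** Let $G$ be a graph of degree at most $D$, and take its edges as constraints. Note that $p(\Delta^0,t)=1$.

(a) *Colourings.* Forbid equal letters at the ends of an edge. Then $m_c\le1$, so the system is sparse when $q\ge17D$. The lists $L_v$ may vary with $v$.

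(b) *Homomorphisms.* Let $H$ be a graph on $q$ vertices, and forbid the pairs that are not edges of $H$. The system is sparse if every vertex of $H$ has at most $q/(17D)$ non-neighbours, itself included.

From now on the system is sparse. In Sections 1 to 3 we work inside a finite set $S\subset V$, and we fix a total order on the constraints contained in $S$.

**1.3 The erasing operator.** Let $z$ be an assignment whose domain contains $v$, such that $z\setminus v$ is admissible. Every constraint violated by $z$ contains $v$. We define a combination $R_v(z)$ of admissible assignments by induction on the size of the domain.

If $z$ is admissible, put $R_v(z)=z$. Otherwise let $c$ be the first violated constraint, and put
$$R_v(z)=\sum_{\emptyset\ne C\subset c\setminus v}(-1)^{|C|-1}R_v(z\setminus C).$$
The sum runs over the cells of the simplex with vertex set $c\setminus v$, each signed by its dimension. For colourings, $R_v$ simply erases all the neighbours of $v$ that have the same colour as $v$.

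**1.4 Lemma.** *For $u\ne v$ one has $R_v(z)\setminus u=R_v(z\setminus u)$.*

*Proof.* This is clear if $z$ is admissible. Otherwise induction gives
$$R_v(z)\setminus u=\sum_{\emptyset\ne C\subset c\setminus v}(-1)^{|C|-1}R_v\big(z\setminus(C\cup u)\big).$$
If $u\notin c$, then $c$ is also the first constraint violated by $z\setminus u$, and the right side is the definition of $R_v(z\setminus u)$.

If $u\in c$, the simplex is a cone with apex $u$. The terms of $C$ and $C\cup u$ cancel for every nonempty $C$ not containing $u$. Only the term $C=\{u\}$ remains. $\square$

**1.5 Lists of cells.** Unfolding the recursion, each term of $R_v(z)$ is obtained by erasing successive cells $C_1,\dots,C_k$ of constraints $c_1<\dots<c_k$.

Once $C_i$ has been erased, there are at most $m_{c_i}q^{|C_i|-1}$ ways of refilling it so as to violate $c_i$. Order the alphabets once and for all, and let $j_i$ be the lexicographic rank of the true filling among these. Then $z$ can be recovered from the resulting assignment and the list
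$$\lambda=\big((c_1,C_1,j_1),\dots,(c_k,C_k,j_k)\big),$$
by refilling $C_k,\dots,C_1$ in turn.

Let $\Lambda_v$ be the set of all lists of this form, including the empty list. Thus the $c_i$ are increasing and contain $v$, the $C_i\subset c_i\setminus v$ are nonempty and disjoint, and $1\le j_i\le m_{c_i}q^{|C_i|-1}$. Put
$$|\lambda|=\sum_i|C_i|,\qquad \dim\lambda=\sum_i(|C_i|-1).$$
The term with list $\lambda$ has sign $(-1)^{\dim\lambda}$.

To count positive and negative terms separately we use the ring $A=\mathbf R[\sigma]/(\sigma^2-1)$, ordered coefficientwise in the basis $1,\sigma$. Sums and products of nonnegative elements are nonnegative.

**1.6 Lemma.** *Let $t\in A$ satisfy $t\ge0$ and $\sigma t^2\le13t$. Then*
$$\sum_{\lambda\in\Lambda_v}\sigma^{\dim\lambda}(t/q)^{|\lambda|}\le\exp(\alpha t).$$

*Proof.* Dropping the requirement that the cells be disjoint, the sum is at most
$$\prod_{c\ni v}\Big(1+\frac{m_c}{q}\;t\;p(\Delta^{|c|-2},\sigma t)\Big).$$
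The hypothesis gives $t(\sigma t)^j\le13^jt$ for all $j$. Hence $t\,p(\Delta^k,\sigma t)\le t\,p(\Delta^k,13)$. We conclude by the inequality $1+s\le\exp s$ for $s\ge0$, and by sparsity. $\square$

Taking $t=1+\sigma$ and then setting $\sigma=1$, we get
$$\sum_{\lambda\in\Lambda_v}(2/q)^{|\lambda|}\le e^{2\alpha}.\tag{1.6.1}$$

## 2. The signed insertion process

**2.1 The three operations.** Fix a total order on $S$. A *state* is an admissible assignment with domain contained in $S$. It is *complete* if its domain is $S$.

Let $y$ be an incomplete state. Its *active vertex* is the least vertex $v\in S$ outside its domain. For $a\in L_v$, let $z$ be the extension of $y$ by $v\mapsto a$, and put
$$y\dashv a=y,\qquad y\vdash a=R_v(z),\qquad y\perp a=R_v(z)\setminus v .$$
So we erase the newcomer, or its opponents, or both. Define
$$T_S(y)=\frac1q\sum_{a\in L_v}\big(y\dashv a+y\vdash a-y\perp a\big).\tag{2.1.1}$$

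When $z$ is admissible the first and third terms cancel, and we discard them. We expand the other terms as in 1.5 and call the individual summands *moves*. Each move has weight $\pm1/q$. A *run* is a finite sequence of consecutive moves, and its weight is the product of their weights.

**2.2 Codes.** Let $U$ be the set of unassigned vertices of $S$, and let $v=\min U$. Each move receives a *label* as follows.

| label | sign of the move | change in $\lvert U\rvert$ |
|---|---|---|
| $(\dashv,j)$ | $+1$ | $0$ |
| $(\vdash,\lambda)$ | $(-1)^{\dim\lambda}$ | $\lvert\lambda\rvert-1$ |
| $(\perp,\lambda,a)$, with $\lambda$ nonempty | $(-1)^{1+\dim\lambda}$ | $\lvert\lambda\rvert$ |

Here $j$ is the rank of $a$ among the letters that make $z$ inadmissible. So $1\le j\le\sum_{c\ni v}m_c\le\alpha q$.

The set $U$ and the label determine the next set of unassigned vertices. A *code from $U$* is a formal sequence of such labels. At each stage the current set must be nonempty, the label must refer to its least element, and the cells in the label must avoid it. We do not require that a code come from a run.

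**2.3 Lemma.** *A run is determined by its initial set $U$, its code and its final state.*

*Proof.* The set $U$ and the code determine all the active vertices. We then undo the moves, starting from the last.

For $(\dashv,j)$ the state has not changed, and $j$ gives $a$. For $(\vdash,\lambda)$ we recover $z$ by 1.5. For $(\perp,\lambda,a)$ we first give the letter $a$ to $v$, and then recover $z$ by 1.5. $\square$

**2.4 Proposition.** *The sum of the absolute weights of the runs of length $N$ from a given state is $O((3/4)^N)$.*

*Proof.* Give to a label the value $q^{-1}(2/q)^{h}$, where $h$ is its change in $|U|$. By (1.6.1), the values of the labels available at any stage add up to at most
$$\tfrac12e^{2\alpha}+\alpha+(e^{2\alpha}-1)<\tfrac34 .$$
The product of the values along a code of length $N$ is at least $q^{-N}(2/q)^{|S|}$. So the number of such codes from a given set is at most $q^N(q/2)^{|S|}(3/4)^N$. There are at most $(q+1)^{|S|}$ final states, and Lemma 2.3 applies. $\square$

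**2.5 The signed measure.** For a state $y$, let $\mu_S(y)\in\mathbf R[\Omega_S]$ be the weighted sum of the final states of all runs from $y$ to a complete state. The series converges absolutely. Extending $\mu_S$ linearly, we have
$$\mu_S(x)=x\ \text{ for $x$ complete},\qquad \mu_S(y)=\mu_S(T_Sy)\ \text{ for $y$ incomplete}.$$
By 2.4, any function of the state that satisfies the second equation is determined by its values on complete states.

Let $P_S(x)$ be the coefficient of $x$ in $\mu_S(\emptyset)$, where $\emptyset$ is the empty assignment. In particular $P_\emptyset=1$.

## 3. Marginals and independence of the order

**3.1 Proposition.** *Let $u\in S$, and give $S\setminus u$ the induced orders. For every state $y$,*
$$\mu_S(y)\setminus u=\mu_{S\setminus u}(y\setminus u).$$

*Proof.* Both sides agree when $y$ is complete. By 2.5 it suffices to show that the right side is unchanged when an incomplete state $y$ is replaced by $T_Sy$. Let $v$ be the active vertex.

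If $v=u$, the terms $y\vdash a$ and $y\perp a$ become equal once $u$ is erased. So $(T_Sy)\setminus u=y\setminus u$.

If $v\ne u$, then $v$ is also the active vertex of $y\setminus u$ in $S\setminus u$. Formula (2.1.1) and Lemma 1.4 give $(T_Sy)\setminus u=T_{S\setminus u}(y\setminus u)$, and we apply 2.5 to $S\setminus u$. $\square$

**3.2 Theorem.** *For $S$ nonempty, $P_S$ is the only real function on $\Omega_S$ such that:*

*(i) for every $u\in S$, its marginal on $S\setminus u$ is $P_{S\setminus u}$;*

*(ii) it has the form $x\mapsto\sum_{v\in S}g_v(x\setminus v)$ for some functions $g_v$.*

*Consequently $P_S$ does not depend on the chosen orders, and it is preserved by isomorphisms of the systems induced on finite sets.*

*Proof.* Property (i) is 3.1 for $y=\emptyset$.

A run ending at a complete state $x$ ends with a move of weight $1/q$ from some state $x\setminus v$ to $x$. Conversely, for each $v$ there is exactly one such move. So (ii) holds, where $q\,g_v(y)$ is the total weight of the runs from $\emptyset$ to $y$.

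Let $Q$ be the difference of two solutions. It has the form (ii), and all its marginals on the sets $S\setminus v$ vanish. Hence
$$\sum_{x\in\Omega_S}Q(x)^2=\sum_{v\in S}\ \sum_{y\in\Omega_{S\setminus v}}g_v(y)\sum_{x\setminus v=y}Q(x)=0 .$$
So $Q=0$. The last assertion follows by induction on $|S|$. $\square$

**3.3 Corollary.** *Let $S=S'\sqcup S''$, and suppose that no constraint contained in $S$ meets both parts. Then $P_S=P_{S'}\otimes P_{S''}$.*

*Proof.* We have $\Omega_S=\Omega_{S'}\times\Omega_{S''}$, and we may assume that both parts are nonempty. The product satisfies (ii) because $P_{S'}$ does. It satisfies (i) by induction on $|S|$. $\square$

**3.4 Relationship with the colourings of the line.** The four-colouring of [H-L1] is defined on proper words by
$$P(x_1\cdots x_n)=\frac1{2(n+1)}\sum_iP(x_1\cdots\widehat{x_i}\cdots x_n).$$
It therefore has the form (ii). So do the symmetric colourings of [H-L2], whose recursion has other coefficients. The uniqueness argument in 3.2 does not use sparsity. Hence conditions (i) and (ii) characterize those colourings, and our measures extend them to other graphs.

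## 4. Positivity

**4.1 Theorem.** *For a sparse system, a finite set $S$, a vertex $v\in S$ and $x\in\Omega_S$, one has*
$$\frac{0.82}{q}\,P_{S\setminus v}(x\setminus v)\ \le\ P_S(x)\ \le\ \frac{1.23}{q}\,P_{S\setminus v}(x\setminus v).$$
*In particular $P_S(x)>0$.*

**4.2 Corollary.** *A sparse system carries a random admissible assignment $X$ with domain $V$, whose law on each finite set $S$ is $P_S$. Its law is invariant under the automorphisms of the system. Its restrictions to two disjoint sets are independent whenever no constraint meets both.*

**4.3 Corollary.** *Let $G$ be a graph of degree at most $D$, where $D\ge1$, and let $q\ge17D$. Then $G$ has a one-dependent $q$-colouring whose law is invariant under the automorphisms of $G$ and the permutations of the colours.*

*More generally, for any lists of $q$ colours, $G$ has a one-dependent colouring from these lists. Its law on a set of vertices depends only on the induced subgraph and on the lists of those vertices.*

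**4.4 Corollary.** *One has $e\,d<q(d)\le34d$, and the upper bound is attained by an isometry-invariant colouring. On the $D$-regular tree, with $D\ge2$, the least number of colours of an automorphism-invariant one-dependent colouring lies between $e(D-1)$ and $17D$.*

*Proof of the Corollaries.* By 3.2(i) and 4.1, the $P_S$ form a consistent family of probability measures. Kolmogorov's extension theorem gives $X$. Invariance follows from 3.2. Independence follows from 3.3, since it is enough to test it on finite sets.

Corollary 4.3 is Example 1.2(a), and it gives the upper bounds in 4.4.

For the lower bounds we quote [H-L1]. A one-dependent $q$-colouring with identically distributed coordinates requires $q\ge(d+1)^{d+1}/d^d$ on $\mathbf Z^d$, and $q\ge D^D/(D-1)^{D-1}$ on the $D$-regular tree. It remains to use $(1+1/n)^{n+1}>e$. $\square$

*Proof of Theorem 4.1.* We argue by induction on $|S|$. Thus we assume the inequalities, and hence positivity, for all proper subsets of $S$. Put
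$$K=\frac{1.23}{0.82}=\frac32,\qquad Y=1.23+0.18\,\sigma\in A .$$
There are five steps.

1. We express $P_S$ by inserting $v$ last.
2. We compare the values of $P_{S\setminus v}$ that occur.
3. We check a numerical inequality for $Y$.
4. We deduce that $Y$ bounds the generating series of codes.
5. We separate the positive runs from the negative ones.

*1. First step.* By 3.2 we may choose an order in which $v$ is the greatest vertex. Then $v$ first becomes active when all the other vertices are assigned. Until then the run is a run for $S\setminus v$. Cutting the runs at that moment gives
$$P_S(x)=\sum_\rho w(\rho)\,P_{S\setminus v}(x_\rho).\tag{4.1.1}$$
Here $\rho$ ranges over the runs from a state $x_\rho\in\Omega_{S\setminus v}$ to $x$, and $w(\rho)$ is the weight of $\rho$. By Lemma 2.3, distinct runs in this sum have distinct codes from $\{v\}$ to $\emptyset$.

*2. Second step.* Let $r(\rho)$ be the sum of the numbers $|\lambda|$ in the code of $\rho$. The assignments $x_\rho$ and $x\setminus v$ differ on a set $B$ of at most $r(\rho)$ vertices, since a letter can change only after being erased.

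Remove the vertices of $B$ one at a time. Use the inductive upper bound for $x_\rho$ and the inductive lower bound for $x\setminus v$. Both computations end at the same assignment, so
$$0<P_{S\setminus v}(x_\rho)\le K^{r(\rho)}P_{S\setminus v}(x\setminus v).\tag{4.1.2}$$

*3. Third step.* The element $t=KY=1.845+0.27\,\sigma$ satisfies
$$\sigma t^2=0.9963+3.476925\,\sigma\le13\,t .$$
So Lemma 1.6 applies to it. Write $E=\exp(\alpha t)=E_0+E_1\sigma$. Then
$$E_0=e^{1.845/17}\cosh(0.27/17)<1.1148,\qquad E_1=e^{1.845/17}\sinh(0.27/17)<0.0178 .$$
We claim that
$$E+\alpha Y+\sigma Y(E-1)\le Y.\tag{4.1.3}$$
The coefficient of $1$ on the left is at most
$$1.1148+0.0724+0.18\times0.1148+1.23\times0.0178<1.2298 .$$
The coefficient of $\sigma$ is at most
$$0.0178+0.0106+1.23\times0.1148+0.18\times0.0178<0.1729 .$$
This proves the claim.

*4. Fourth step.* Give the labels the following values in $A$:
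$$(\dashv,j)\mapsto\frac1q,\qquad(\vdash,\lambda)\mapsto\sigma^{\dim\lambda}\Big(\frac Kq\Big)^{|\lambda|},\qquad(\perp,\lambda,a)\mapsto\frac{\sigma^{1+\dim\lambda}}q\Big(\frac Kq\Big)^{|\lambda|}.$$
The value of a code is the product of the values of its labels. Let $W_N(U)$ be the sum of the values of the codes from $U$ to $\emptyset$ of length at most $N$. We show by induction on $N$ that
$$W_N(U)\le Y^{|U|}.$$

We have $W_N(\emptyset)=1$, and $W_0(U)=0$ for $U\ne\emptyset$. For $U\ne\emptyset$, sort the codes by their first label, and use the table in 2.2 and Lemma 1.6.

- The labels of type $\vdash$ contribute at most $Y^{|U|-1}E$ to $W_{N+1}(U)$.
- Those of type $\dashv$ contribute at most $\alpha Y^{|U|}$.
- Those of type $\perp$, for which there are $q$ choices of $a$, contribute at most $\sigma Y^{|U|}(E-1)$.

By (4.1.3) the total is at most $Y^{|U|}$. In particular the values of all the codes from $\{v\}$ to $\emptyset$ add up to at most $Y$.

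*5. Fifth step.* Consider a run $\rho$ in (4.1.1). It starts with one unassigned vertex and ends with none, so it has exactly $r(\rho)+1$ moves of type $\vdash$. Hence the value of its code is $q\,|w(\rho)|K^{r(\rho)}$ if $w(\rho)>0$, and $\sigma$ times this number if $w(\rho)<0$. The fourth step gives
$$\sum_{w(\rho)>0}q\,w(\rho)K^{r(\rho)}\le1.23,\qquad\sum_{w(\rho)<0}q\,|w(\rho)|K^{r(\rho)}\le0.18 .$$
With (4.1.1) and (4.1.2), the first inequality proves the upper bound.

For the lower bound, the run of length one from $x\setminus v$ to $x$ contributes exactly $q^{-1}P_{S\setminus v}(x\setminus v)$. The other positive runs only add to this. The negative runs subtract at most $0.18$ times this amount. $\square$

## 5. Colourings with $D+1$ colours

The list version of Corollary 4.3 can be combined with the degree-halving method of distributed computing, cf. [B, F-H-K]. We use the following theorem of Kuhn [K].

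*Suppose given an $M$-colouring of a graph of degree at most $\delta$, and an integer $b$ with $1\le b\le\delta$. A deterministic distributed algorithm, running for $O(\log^*M)$ rounds, partitions the vertices into $O(\delta^2/b^2)$ classes, each inducing a subgraph of degree at most $b$.*

Here $\log^*$ is the iterated logarithm.

**5.1 Theorem.** *Every graph $G$ of degree at most $D$, where $D\ge2$, has an automorphism-invariant $k$-dependent colouring with $D+1$ colours, with $k=O(\log D\,\log^*D)$. The implied constant is absolute.*

**5.2 Lemma.** *Let $(Z_v)$ be $k$-dependent, with $k\ge1$. Suppose that $Z_v$ specifies whether $v$ belongs to a set $U$ and, if so, a list of $17b$ colours. Suppose that $G[U]$ always has degree at most $b$. Conditionally on $Z$, let $X$ be the colouring of $G[U]$ given by 4.3. Then $(Z,X)$ is $k$-dependent.*

*Proof.* Let $S'$ and $S''$ be finite sets at distance greater than $k$. Given $Z$, the restrictions of $X$ to these sets are independent. Their conditional laws depend only on $Z|_{S'}$ and $Z|_{S''}$ respectively, and these two are independent. $\square$

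*Proof of Theorem 5.1.* We extend a partial colouring in phases. Call a colour *available* at $v$ if no neighbour of $v$ has it. An uncoloured vertex always has more available colours than uncoloured neighbours. Let $\delta$ bound the degree of the graph $H$ induced by the uncoloured vertices. Initially $\delta=D$.

Suppose that $\delta\ge34$, and put $b=\lfloor\delta/34\rfloor$. Sample an auxiliary $17\delta$-colouring of $H$ by 4.3. Apply Kuhn's algorithm to it, which gives a number of classes bounded by an absolute constant.

Treat the classes in turn. In the current class, let $U$ be the set of vertices with at least $\delta/2$ available colours. Give each of them the list of its $17b$ smallest available colours, and colour $G[U]$ by 4.3. A vertex left uncoloured had fewer than $\delta/2$ available colours at its turn, hence fewer than $\delta/2$ uncoloured neighbours. So after this phase we may replace $\delta$ by $\lfloor\delta/2\rfloor$.

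Once $\delta<34$, sample an auxiliary colouring of $H$ with $17\times34$ colours. Treat its colour classes in turn, giving each vertex its smallest available colour. This completes the colouring.

By Lemma 5.2, the sampling operations do not increase the range of dependence. A deterministic rule of radius $r$ increases it by at most $2r$. So each of the $O(\log D)$ phases adds $O(\log^*D)$ to the range.

If the distributed algorithm needs a numbering of the edges at each vertex, we choose these numberings uniformly and independently. Every operation then preserves invariance under automorphisms. $\square$
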